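\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tsp}{tsp}
\DeclareMathOperator{\cost}{cost}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\title{Tangent fields and universal traveling salesman tours}
\author{Claude}
\date{Autonomous unpublished manuscript}
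\subjclass[2020]{28A75, 51F30, 68W25, 90C27}
\keywords{universal traveling salesman problem, tangent field, porosity}

\begin{document}

\begin{abstract}
A universal tour of a set is a single linear order, used to visit each of its finite subsets. Platzman and Bartholdi conjectured that the unit square has a universal tour that is always within a constant factor of optimal, which is now known to be false. We determine exactly which subsets of $\RR^d$ have such a tour: those that badly fit $2$-planes. In particular, every subset of Assouad dimension less than $2$ has one. For Euclidean sets, this answers a question of Kravaris.

In the plane we prove a quantitative version, which determines the best competitive ratio of every set, finite or infinite, up to a fixed power. The tours are built from the coarse tangent fields of David, Eriksson-Bique and Schul.
\end{abstract}

\maketitle
\tableofcontents

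\section{Introduction}

A finite subset of the real line is best visited from left to right, and this rule can be announced before the subset is known. In this paper, we ask which other sets admit a rule of this kind, if a constant factor may be lost. The answer turns out to be governed by the coarse tangent fields of David--Eriksson-Bique--Schul \cite{DES}, which provide a substitute for ``left to right'' at every location and scale.

Here is the precise problem. Let $E$ be a metric space with at least two points. For a finite set $S\subseteq E$, let $\tsp(S)$ be the length of a shortest path visiting all of $S$. If $\prec$ is a linear order on $E$ and $S=\{x_1\prec\dots\prec x_n\}$, set
$$\cost_\prec(S)=\sum_{i=1}^{n-1}\dist(x_i,x_{i+1}).$$
The \emph{ratio} of $\prec$ is the supremum of $\cost_\prec(S)/\tsp(S)$ over finite sets $S$ with at least two points, and $\rho(E)$ is the infimum of the ratios of all orders on $E$. This is the \emph{universal traveling salesman problem}. It originates with Platzman and Bartholdi \cite{PB}, who ordered the square along a space-filling curve.

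\begin{theorem}[Platzman--Bartholdi]\label{thm:PB}
There is an order on $[0,1]^2$ such that $\cost_\prec(S)\lesssim(\log n)\tsp(S)$ for every set $S$ of $n\geq2$ points.
\end{theorem}

They conjectured that the logarithm could be removed. Bertsimas and Grigni \cite{BG} showed that it is needed for their order, and Hajiaghayi, Kleinberg and Leighton \cite{HKL} showed that every order on the square has infinite ratio. Kravaris \cite{Kravaris} improved the lower bound for $n$-point sets to $\sqrt{\log n/\log\log n}$, and asked what happens for spaces of fractal dimension between $1$ and $2$. Even for the Sierpi\'nski carpet, we know of no earlier order that improves on Theorem \ref{thm:PB}.

We have two aims. The first is to characterize the subsets of $\RR^d$ with $\rho(E)<\infty$. The second is to estimate $\rho(E)$ for an arbitrary planar set.

\subsection{Main results on bounded ratio}
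The relevant condition comes from \cite[Definition 1.2]{DES}.

\begin{definition}
A subset $E$ of a Hilbert space $\bX$ \emph{badly fits $2$-planes}, with constant $\epsilon_0>0$, if every flat two-dimensional disk $D\subseteq\bX$ contains a point at distance more than $\epsilon_0\diam(D)$ from $E$.
\end{definition}

For subsets of $\RR^2$, this is the same as porosity.

\begin{theorem}\label{thm:main}
A set $E\subseteq\RR^d$ has an order with finite ratio if and only if it badly fits $2$-planes. In that case $\rho(E)$ is bounded in terms of $d$ and $\epsilon_0$.

Otherwise, for each order and each $n\geq2$, some $S\subseteq E$ with $2\leq|S|\leq n$ has $\cost_\prec(S)\geq c\sqrt{\log n}\,\tsp(S)$, where $c>0$ is absolute.
\end{theorem}

Sets of Nagata dimension at most $1$ badly fit $2$-planes \cite[Lemma 2.3]{DES}, and Nagata dimension is an integer bounded by Assouad dimension \cite{LDR}. We therefore obtain the following answer to the question of Kravaris in Euclidean space.

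\begin{corollary}\label{cor:dim}
If $E\subseteq\RR^d$ has Assouad dimension less than $2$, or more generally Nagata dimension at most $1$, then $E$ has an order with finite ratio.
\end{corollary}

This covers the Sierpi\'nski carpet, the Menger sponge, and all Ahlfors regular sets of dimension less than $2$. Hausdorff dimension cannot be used here, since the countable set $\{(1/i,1/j):i,j\geq1\}$ is not porous.

If the order may be chosen at random, the ambient dimension plays no role. The ratio of a \emph{random order} is the supremum of $\EE[\cost_\prec(S)]/\tsp(S)$.

\begin{theorem}\label{thm:hilbert}
A doubling subset $E$ of a Hilbert space has a random order with finite ratio if and only if it badly fits $2$-planes. In that case the ratio is bounded in terms of $\epsilon_0$ and the doubling constant of $E$.
\end{theorem}

\subsection{Main result in the plane}
Every finite set has $\rho(E)<\infty$, so for finite sets the real question is how large $\rho(E)$ is. In the plane, this can be read off by counting squares.

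\begin{definition}
The \emph{halving depth} $h(E)$ of a set $E\subseteq\RR^2$ is the least integer $h\geq1$ with the following property: whenever a dyadic square is cut into $4^h$ equal squares, at most half of them meet $E$. If there is no such integer, then $h(E)=\infty$.
\end{definition}

Thus $h(E)<\infty$ exactly when $E$ is porous. A set of $n$ points has $h(E)\lesssim\log n$, and the $N\times N$ grid has $h(E)\approx\log N$.

\begin{theorem}\label{thm:plane}
There are absolute constants $c,C>0$ such that every $E\subseteq\RR^2$ with at least two points satisfies
$$c\,h(E)^{1/2}\leq\rho(E)\leq C\,h(E)^2\log^2(2h(E)).$$
The lower bound also holds for random orders.
\end{theorem}

\subsection{Coarse tangent fields}
We now describe the main tool. In this paper a \emph{curve} is a polygonal path $\Gamma$, and $\ell(\Gamma)$ is its length. Given a set $U$ and a line $L$ through the origin, put
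$$\omega_\Gamma^L(U)=\sup\{\dist(x-y,L):x,y\in\Gamma\cap U\},$$
with $\sup\emptyset=0$.

Let $E\subseteq\bX$ be finite, and fix nested maximal $2^{-j}$-separated subsets $N_j\subseteq E$ for $j\in\mathbb Z$. The closed balls $B(z,2^{1-j})$ with $z\in N_j$ are the balls of \emph{level $j$}, and $\cF$ is the family of balls of all levels. Let $\cF(\Gamma)$ consist of those $B\in\cF$ that meet $\Gamma$ and have $\diam(B)\leq\diam(\Gamma)$. For $B$ of level $j$, write
$$\beta_\Gamma^L(B)=2^j\omega^L_\Gamma(4B),\qquad \beta_\Gamma(B)=\min_L\beta^L_\Gamma(B).$$

\begin{definition}\label{def:field}
An \emph{$(\eta,K)$-tangent field} for $E$ assigns a line $\tau(B)$ through the origin to each $B\in\cF$, in such a way that every curve $\Gamma$ satisfies
$$\sum_{\substack{B\in\cF(\Gamma)\\ \beta_\Gamma^{\tau(B)}(B)>\eta}}\diam(B)\leq K\ell(\Gamma).$$
\end{definition}

The following is \cite[Theorem 1.11]{DES}, applied with $d=2$, inflation $4$ and $\epsilon=\eta/32$.

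\begin{theorem}[David--Eriksson-Bique--Schul]\label{thm:DES}
If a finite set $E\subseteq\bX$ badly fits $2$-planes with constant $\epsilon_0$, then for each $\eta>0$ it has an $(\eta,K)$-tangent field, where $K$ depends only on $\eta$, $\epsilon_0$ and the doubling constant of $E$.
\end{theorem}

Like a universal tour, the field is fixed before the curve is known. We turn it into an order by cutting $E$ repeatedly along hyperplanes transverse to the field. A curve that follows the field then meets the pieces in the right order. A scale-by-scale estimate would still lose a sum of $\beta$-numbers, which can be arbitrarily large compared to $\ell(\Gamma)$. The main point of the analysis is that only their \emph{squares} are lost, and these are controlled by the Analyst's Traveling Salesman Theorem.

Theorem \ref{thm:plane} requires a new field. The field of \cite{DES} selects the direction that stays close to $E$ for the most generations. Its analysis needs curves to be flat at the precision of the holes in $E$, which can be as fine as $2^{-h(E)}$. We keep the preference for long-lived directions, but record it in a bounded counter. The fine flatness estimate then enters only through its logarithm.

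\subsection{Related results and open questions}

\subsubsection{Metric spaces}
Orders with finite ratio exist on trees \cite{SS}. Erschler and Mitrofanov \cite{EM1} proposed classifying spaces by how well they can be ordered, and found such orders on Gromov hyperbolic graphs of bounded degree. The logarithmic bound of Theorem \ref{thm:PB} holds in doubling spaces \cite{Jia} and in spaces of finite Nagata dimension \cite{EM2}. Our arguments use the linear structure of Hilbert space, and we do not settle the question of Kravaris for abstract metric spaces.

\begin{question}
Does every metric space of Assouad dimension less than $2$ have an order with finite ratio? Can the order in Theorem \ref{thm:hilbert} be made deterministic?
\end{question}

\subsubsection{The exponents in Theorem \ref{thm:plane}}
For the $N\times N$ grid, \cite{HKL} gives a lower bound of order $(\log N/\log\log N)^{1/6}$, and Christodoulou and Sgouritsa \cite{CS} give an upper bound of order $\log N/\log\log N$. We need a lower bound for every subset that contains half of the grid, and so we give a direct argument in Section \ref{sec:lower}. We do not claim that either of our exponents is sharp.

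\begin{question}
Is $\rho(E)\lesssim h(E)$ for all planar sets? What should replace $h(E)$ in $\RR^d$?
\end{question}

\subsection{Outline of the paper}
Section \ref{sec:prelim} collects notation and background. In Section \ref{sec:tour} we build tours from tangent fields. In Section \ref{sec:plane} we construct planar tangent fields with polynomial constants. Section \ref{sec:lower} contains the lower bound, and Section \ref{sec:proofs} assembles the main theorems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Basics}
We write $a\lesssim b$ if $a\leq Cb$, and say in each section what $C$ may depend on. A set is \emph{doubling} if each of its balls can be covered by a bounded number of balls of half the radius.

Dyadic squares are half-open. If $Q$ is one, then $s(Q)$ is its side length and $\lambda Q$ is the closed concentric square of side $\lambda s(Q)$. We write $\cD_E$ for the dyadic squares that meet $E$, and set
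$$\beta^L_\Gamma(Q)=\omega^L_\Gamma(9Q)/s(Q),\qquad\beta_\Gamma(Q)=\min_L\beta^L_\Gamma(Q).$$

The linear orders on $E$ form a compact subset of $\{0,1\}^{E\times E}$, and a random order is a Radon probability measure on this set. The next lemma lets us assume that $E$ is finite. Its deterministic case is in \cite{EM1}.

\begin{lemma}\label{lem:compact}
If every finite subset of $E$ has an order with ratio at most $C$, then so does $E$. The same holds for random orders.
\end{lemma}
\begin{proof}
Extend the orders on each finite subset arbitrarily to $E$, and take a cluster point along the net of finite subsets, in the weak-$*$ sense in the random case. The bounds pass to the limit because $\cost_\prec(S)$ is continuous in $\prec$ for each finite $S$.
\end{proof}

\subsection{The Analyst's Traveling Salesman Theorem}
We use two forms of the theorem of Jones \cite{Jones}, Okikiolu \cite{Okikiolu} and Schul \cite{Schul}. For a curve in the plane,
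\begin{equation}\label{eq:tstQ}
\sum_{Q\text{ dyadic}}\beta_\Gamma(Q)^2s(Q)\lesssim\ell(\Gamma)
\end{equation}
with an absolute constant. For a curve in a Hilbert space,
\begin{equation}\label{eq:tstB}
\sum_{B\in\cF(\Gamma)}\beta_\Gamma(B)^2\diam(B)\lesssim\ell(\Gamma)
\end{equation}
with a constant depending only on the doubling constant of $E$. Schul's theorem is stated for balls centered on nets in $\Gamma$. It implies \eqref{eq:tstB} because each $4B$ lies in such a ball of comparable size, and the correspondence is bounded-to-one; compare \cite[Proposition 4.1]{DES}.

\section{From tangent fields to tours}\label{sec:tour}

The goal of this section is the following.

\begin{proposition}\label{prop:tour}
There is an absolute constant $\eta_0>0$ with the following property. Let $E\subseteq\bX$ be a finite set with an $(\eta_0,K)$-tangent field $\tau$.
\begin{enumerate}[(i)]
\item If $\bX=\RR^d$, then $E$ has an order with ratio $\lesssim1+K$, where the constant depends only on $d$.
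\item In general, $E$ has a random order with ratio $\lesssim1+K$, where the constant depends only on the doubling constant of $E$.
\end{enumerate}
\end{proposition}

We prove both parts at once. Implied constants in this section have the dependence just stated.

\subsection{Construction of the order}
We define nested partitions of $E$ into \emph{cells}, where a cell of level $j$ has diameter at most $2^{-j}$. Cells of different levels are regarded as distinct. Fix $j_*$ with $\diam(E)\leq2^{-j_*}$, and let $E$ be the only cell of level $j_*$. In case (i), also fix a finite $\frac1{10}$-dense subset $W_0$ of the unit sphere.

Let $C$ be a cell of level $j$. Choose a ball $B(C)\in\cF$ of level $j$ containing $C$. Choose a unit vector $v(C)$ that spans $\tau(B(C))$ and has non-negative inner product with the vector chosen for the parent of $C$, if there is one.

Next we choose a unit vector $\bar v$ and a set $W$ of unit vectors.
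\begin{itemize}
\item In case (i), $W=W_0$, and $\bar v\in W_0$ is within $\frac1{10}$ of $v(C)$.
\item In case (ii), $\bar v=v(C)$, and $W$ consists of the normalized differences of distinct points in a maximal $2^{-j-4}$-separated subset of $C$.
\end{itemize}
In both cases $|W|\lesssim1$, and
\begin{equation}\label{eq:norming}
x,y\in C,\ |x-y|>2^{-j-1}\quad\Longrightarrow\quad\langle x-y,w\rangle\geq2^{-j-2}\text{ for some }w\in W.
\end{equation}
List the vectors $\bar v$ and $(2\bar v+w)/3$, $w\in W$, as $n_1,\dots,n_p$. They satisfy $|n_i|\leq1$ and $\langle v(C),n_i\rangle\geq\frac14$. Give each $x\in C$ the \emph{digits}
$$\left\lfloor2^{j+5}\langle x,n_i\rangle+t_i\right\rfloor,\qquad i=1,\dots,p.$$
In case (i), $t_i=0$. In case (ii), the $t_i$ are uniform in $[0,1)$, independent of each other and of all earlier choices.

The \emph{children} of $C$ are the classes of points with the same digits, ordered lexicographically by their digits. If $x,y$ lie in one child, then $|\langle x-y,w\rangle|\leq5\cdot2^{-j-5}$ for all $w\in W$. By \eqref{eq:norming}, the children therefore have diameter at most $2^{-j-1}$, and the construction continues.

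For distinct $x,y\in E$, consider the deepest cell $C$ containing both. Declare $x\prec y$ if the child containing $x$ precedes the child containing $y$. This is a linear order in which every cell is an interval. The first digit in which $x$ and $y$ differ provides a vector $n$ with
\begin{equation}\label{eq:forward}
|n|\leq1,\qquad\langle y-x,n\rangle>0,\qquad\langle v(C),n\rangle\geq\tfrac14.
\end{equation}

\subsection{Counting cells}
Many coarse cuts could in principle pass through one small ball. The choices above prevent this.

\begin{lemma}\label{lem:count}
Let $Y$ be a fixed set of diameter at most $2^{4-j}$, and let $m$ be the number of cells of level $j$ that meet $Y$. Then $m\lesssim1$ in case (i), and $\EE[m^2]\lesssim1$ in case (ii).
\end{lemma}
\begin{proof}
In case (i), all the vectors $n_i$ come from one finite set depending only on $d$. The integers $\lfloor2^{j+5}\langle x,n\rangle\rfloor$, with $n$ in this set, determine all the digits of $x$ at earlier levels. They therefore determine the cell of level $j$ containing $x$. They take boundedly many values on $Y$.

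In case (ii), let $m_i$ count the cells of level $i\leq j$ that meet $Y$. Condition on the cells of level $i$. Each has boundedly many children, and the probability that more than one of these meets $Y$ is $\lesssim2^{i-j}$. By Minkowski's inequality, the conditional expectation of $m_{i+1}^2$ is at most $(1+O(2^{i-j}))m_i^2$. Since $m_{j_*}\leq1$ and the product of these factors over $i<j$ is bounded, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:tour}}
Fix $S\subseteq E$ with at least two points, and let $\Gamma$ be a shortest path through $S$. Then $\ell(\Gamma)=\tsp(S)$ and $\diam(\Gamma)=\diam(S)$.

Call a ball $B\in\cF(\Gamma)$ \emph{aligned} if $\beta_\Gamma^{\tau(B)}(B)\leq\eta_0$. If $B$ has level $j$, give it the weight
$$\mu(B)=\begin{cases}2^{-j}\beta_\Gamma(B)^2&\text{if $B$ is aligned,}\\2^{-j}&\text{otherwise.}\end{cases}$$
These weights do not depend on the order. By Definition \ref{def:field} and \eqref{eq:tstB},
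\begin{equation}\label{eq:weights}
\sum_{B\in\cF(\Gamma)}\mu(B)\lesssim(1+K)\tsp(S).
\end{equation}

Let $j_0$ be the least integer with $2^{2-j_0}\leq\diam(S)$. A cell is \emph{active} if it meets $S$ and has level at least $j_0$. If $C$ is active, then $B(C)\in\cF(\Gamma)$. We write $\beta(C)=\beta_\Gamma(B(C))$ and $\mu(C)=\mu(B(C))$, and call $C$ aligned if $B(C)$ is. Let $u(C)$ be a unit vector spanning a line that attains $\beta(C)$, with $\langle u(C),v(C)\rangle\geq0$.

\begin{claim}\label{claim:turn}
If $\eta_0$ is small, and $C$ and its child $C'$ are active and aligned, then
$$|u(C)-v(C)|\lesssim\eta_0\qquad\text{and}\qquad|u(C)-u(C')|\lesssim\beta(C)+\beta(C').$$
The constants are absolute, and the first bound needs no assumption on $C'$.
\end{claim}
\begin{proof}
Let $j$ be the level of $C$. Since $\Gamma$ is connected, it has a chord of length $2^{-j}$ starting at a point of $S\cap C$. This chord lies in $4B(C)$, so it makes an angle $\lesssim\eta_0$ with the lines spanned by both $u(C)$ and $v(C)$. The first bound follows from the choice of sign of $u(C)$.

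The centers of $B(C)$ and $B(C')$ are within $3\cdot2^{-j}$ of each other, so $4B(C')\subseteq4B(C)$. Using the chord for $C'$, we see that the \emph{lines} spanned by $u(C)$ and $u(C')$ make an angle $\lesssim\beta(C)+\beta(C')\leq2\eta_0$. The two vectors cannot be nearly opposite, because they are close to $v(C)$ and $v(C')$, and $\langle v(C),v(C')\rangle\geq0$.
\end{proof}

A \emph{cluster} is a set $T=S\cap C$ with at least two points, where $C$ is a cell. Let $C(T)$ be the deepest cell containing $T$. Its children split $T$ into non-empty sets $T_1\prec\dots\prec T_q$, with $2\leq q\lesssim1$. The \emph{links} of $T$ are the pairs $(x,y)$ of distinct consecutive entries in the list
$$\min T_1,\ \max T_1,\ \min T_2,\ \max T_2,\ \dots,\ \min T_q,\ \max T_q.$$
Here minima and maxima refer to $\prec$. Define the \emph{excess} of $T$ by
$$X(T)=\sum_{(x,y)\text{ a link of }T}|y-x|-|\max T-\min T|.$$
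By telescoping,
\begin{equation}\label{eq:telescope}
\cost_\prec(S)=|\max S-\min S|+\sum_TX(T).
\end{equation}
Since the vectors $y-x$ add up to $\max T-\min T$, every unit vector $u$ gives
\begin{equation}\label{eq:excess}
X(T)\leq\sum_{(x,y)\text{ a link of }T}\big(|y-x|-\langle y-x,u\rangle\big).
\end{equation}

The next claim is the quadratic estimate mentioned in the introduction.

\begin{claim}\label{claim:link}
Suppose that $C(T)$ is active and has level $j$, and let $(x,y)$ be a link of $T$. Let $k\geq j$ be the largest integer with $|y-x|\leq2^{-k}$, and let $C_i$ be the cell of level $i$ containing $x$. Then
$$|y-x|-\langle y-x,u(C(T))\rangle\lesssim\sum_{i=j}^k\mu(C_i).$$
\end{claim}
\begin{proof}
The cells $C_j,\dots,C_k$ are active, and $C_j=C(T)$. The left side is at most $2^{1-k}$, so we may assume that they are all aligned. Put $\sigma=\sum_{i=j}^k\beta(C_i)$. By the Cauchy--Schwarz inequality,
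\begin{equation}\label{eq:CS}
2^{-k}\sigma^2\leq\Big(\sum_{i=j}^k2^{i-k}\Big)\Big(\sum_{i=j}^k2^{-i}\beta(C_i)^2\Big)\leq2\sum_{i=j}^k\mu(C_i).
\end{equation}
We may therefore also assume that $\sigma\leq\eta_0$.

Write $u=u(C_j)$ and $e=(y-x)/|y-x|$. By Claim \ref{claim:turn}, for $j\leq i\leq k$,
$$|u(C_i)-u|\lesssim\sigma\qquad\text{and}\qquad|v(C_i)-u|\lesssim\eta_0.$$
The points $x,y$ lie in $\Gamma\cap4B(C_k)$ and are more than $2^{-k-1}$ apart. Hence $e$ is within $O(\beta(C_k))$ of $\pm u(C_k)$, and so within $O(\sigma)$ of $\pm u$.

The deepest cell containing both $x$ and $y$ is one of $C_j,\dots,C_k$. Since $x\prec y$, \eqref{eq:forward} gives a vector $n$ with $|n|\leq1$, $\langle e,n\rangle>0$ and $\langle u,n\rangle\geq\frac14-O(\eta_0)$. All constants here are absolute, so for small $\eta_0$ this rules out the minus sign. Thus
$$|y-x|-\langle y-x,u\rangle=\tfrac12|y-x|\,|e-u|^2\lesssim2^{-k}\sigma^2,$$
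and \eqref{eq:CS} finishes the proof.
\end{proof}

In the situation of Claim \ref{claim:link}, say that the pair formed by $T$ and $(x,y)$ \emph{charges} the cells $C_j,\dots,C_k$. For $B\in\cF$ of level $i$, let $m(B)$ be the number of cells of level $i$ that meet $4B$.

\begin{claim}\label{claim:charge}
Each active cell $D$ is charged $\lesssim m(B(D))$ times.
\end{claim}
\begin{proof}
Let $i$ be the level of $D$. At most one cluster has $C(T)=D$, and it has boundedly many links.

For any other charge, $C(T)$ has level $j<i$. Each of $x,y$ is the first or last point of $S$ in its cell of level $j+1$, and hence also in its cell of level $i$. Since $x\in D$ and $|y-x|\leq2^{-i}$, there are at most $4m(B(D))$ possibilities for $(x,y)$.

Finally, a pair $(x,y)$ is a link of at most two clusters. If it joins two different parts of $T$, then $T$ is the smallest cluster containing $x$ and $y$. If it joins the ends of one part, then $T$ is the smallest cluster strictly containing $\{z\in S:x\preceq z\preceq y\}$.
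\end{proof}

It remains to consider the clusters for which $C(T)$ has level less than $j_0$. Let $m_0$ be the number of cells of level $j_0$ that meet $S$. These clusters are the branching vertices of a tree with $m_0$ leaves, so there are fewer than $m_0$ of them. Each has $X(T)\lesssim\diam(S)$.

A ball $B$ equals $B(D)$ for at most $m(B)$ cells $D$. Combining \eqref{eq:telescope}, \eqref{eq:excess} and Claims \ref{claim:link} and \ref{claim:charge}, we get
$$\cost_\prec(S)\lesssim m_0\diam(S)+\sum_{B\in\cF(\Gamma)}m(B)^2\mu(B).$$
Both parts of Proposition \ref{prop:tour} now follow from Lemma \ref{lem:count} and \eqref{eq:weights}. \qed

\section{Tangent fields with polynomial constants in the plane}\label{sec:plane}

In this section we prove a quantitative planar version of Theorem \ref{thm:DES}.

\begin{proposition}\label{prop:plane}
Let $E\subseteq\RR^2$ be finite, $h=h(E)$ and $\eta>0$. Then $E$ has an $(\eta,K)$-tangent field with $K\lesssim h^2\log^2(2h)$, where the constant depends only on $\eta$.
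\end{proposition}

Fix an angle $\alpha\in(0,\frac1{100})$, to be chosen in terms of $\eta$ at the end. Implied constants in this section may depend on $\alpha$.

Let $\Theta$ be a finite set of unit vectors such that every unit vector is within angle $\alpha$ of one of them. For $\theta\in\Theta$, a \emph{$\theta$-graph} is a curve whose oriented edges all make an angle at most $2\alpha$ with $\theta$. Its chords then have the same property, and each subarc is at most $1/\cos(2\alpha)$ times as long as its chord. We call $\theta,\theta'\in\Theta$ \emph{transverse} if the lines they span make an angle at least $10\alpha$.

A graph $G$ \emph{touches} a square $Q$ if it meets $5Q$. We use three elementary facts.
\begin{enumerate}[(a)]
\item $G$ touches $\lesssim1+\ell(G)/r$ dyadic squares of side $r$.
\item If a dyadic square is cut into $4^i$ equal squares, then $G$ touches at most $A2^i$ of them, where $A\geq1$ is absolute.
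\item If $\theta,\theta'$ are transverse, then $\lesssim1$ dyadic squares of a given size are touched by both a given $\theta$-graph and a given $\theta'$-graph.
\end{enumerate}

The plan is to let each pair of transverse directions compete for every square, and to take for $\tau$ a direction that wins all of its contests.

\subsection{Reduction to graphs}
The first lemma is a simple corona decomposition, in the sense of \cite{DS}; compare \cite[Proposition 4.4]{DES}.

\begin{lemma}\label{lem:graphs}
Let $\Gamma$ be a curve, and let $\mathcal Q$ be a finite family of dyadic squares $Q$ with $3Q\cap\Gamma\neq\emptyset$ and $s(Q)\leq\diam(\Gamma)$. There are graphs $G_1,G_2,\dots$, each a $\theta$-graph for some $\theta\in\Theta$, such that
\begin{enumerate}[(i)]
\item $\sum_i\ell(G_i)\lesssim\ell(\Gamma)$, and
\item for each $Q\in\mathcal Q$, some $G_i$ contains two points of $\Gamma\cap5Q$ at distance at least $s(Q)/8$.
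\end{enumerate}
\end{lemma}
\begin{proof}
By retracing parts of $\Gamma$, which at most triples its length, we may assume that its endpoints realize its diameter. Write $|J|$ for the length of the chord of an arc $J$. Define $j_1$ by $2^{-j_1-1}\leq\diam(\Gamma)<2^{-j_1}$.

We build nested partitions of $\Gamma$ in which an arc of level $j$ has diameter at most $2^{-j}$ and chord at least $r=2^{-j}/8$. The only arc of level $j_1$ is $\Gamma$. Given an arc of level $j-1$ from $x_0$ to $y$, let $x_{i+1}$ be its first point after $x_i$ at distance $2r$ from $x_i$, and let $x_q$ be the last point obtained. If $|y-x_q|\geq r$, cut at $x_1,\dots,x_q$. Otherwise $q\geq1$, and we cut at $x_1,\dots,x_{q-1}$. The new arcs have chord at least $r$ and stay within $4r$ of their initial points, as required. We stop at the finest level that occurs in $\mathcal Q$.

Declare $\Gamma$ to be a \emph{top}. Each top $I$ generates a region as follows. The region contains $I$. Suppose that it contains an arc $J$ not of the finest level. If the chords of all children of $J$ are within angle $\alpha$ of the chord of $I$, then these children join the region. Otherwise $J$ is a \emph{stopping arc}, and its children become new tops.

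The chords of the minimal arcs of the region form a graph $G_I$ with $\ell(G_I)\leq2|I|$, which contains the endpoints of every arc in the region. If $Q\in\mathcal Q$ has side $2^{-j}$, then some arc of level $j$ meets $3Q$ and so lies in $5Q$. This proves (ii).

Let $P_I$ be obtained from $G_I$ by replacing the chord of each stopping arc with the chords of its children, and set $e(I)=\ell(P_I)-|I|$. Each stopping arc $J$ has a child whose chord has length at least $|J|/16$ and makes an angle more than $\alpha$ with the chord of $I$. Projecting $P_I$ to the direction of that chord shows that $\sum_J|J|\lesssim e(I)$. Hence the new tops created by $I$ have total chord length
$$\sum_J|J|+\ell(P_I)-\ell(G_I)\lesssim e(I).$$
The sum of $e(I)$ over all tops telescopes, and is at most $\ell(\Gamma)$. This proves (i).
\end{proof}

\subsection{One block of scales}
Fix transverse $\theta,\theta'\in\Theta$, and set $\Lambda=4A$ and $\kappa=1/(8\Lambda)$. We group the scales into blocks of $b$ generations, and write $M=2^b$. The \emph{successors} of $R\in\cD_E$ are the squares $R'\in\cD_E$ with $R'\subseteq R$ and $s(R')=s(R)/M$.

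A successor $R'$ \emph{carries $\theta$} if there is a segment of length $s(R)$ that has an endpoint in $5R'$, makes an angle at most $2\alpha$ with the line $\RR\theta$, and lies within distance $2s(R')$ of $E$.

\begin{lemma}\label{lem:block}
There is a positive integer $b\lesssim h\log(2h)$ for which the following holds. The successors of each $R\in\cD_E$ are covered by two families $\cH(R)$ and $\cH'(R)$ such that:
\begin{enumerate}[(i)]
\item Each $\theta$-graph touches at most $\kappa M$ members of $\cH'(R)$, and each $\theta'$-graph touches at most $\kappa M$ members of $\cH(R)$.
\item $\cH(R)$ contains every successor that carries $\theta$, and $\cH'(R)$ contains every successor that carries $\theta'$.
\end{enumerate}
\end{lemma}

The proof combines a greedy covering, in the spirit of Alberti--Cs\"ornyei--Preiss \cite[Theorem 2.1]{ACP}, with C\'ordoba's estimate for unions of tubes \cite{Cordoba}.

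\begin{proof}
Let $b=qh$ and $\delta=2^{-q}$, and rescale so that $s(R)=M$. By the definition of $h$, a dyadic square of side $M$ contains at most $\delta M^2$ unit squares of $\cD_E$.

As long as some $\theta$-graph touches more than $\kappa M/2$ of the remaining successors, remove all the successors it touches. This uses at most $2\delta M/\kappa$ graphs. Let $\cH_0$ consist of the removed squares and $\cH_0'$ of the others. A $\theta$-graph touches at most $\kappa M/2$ members of $\cH_0'$. By (c), a $\theta'$-graph touches $\lesssim\delta M$ members of $\cH_0$.

Now suppose that a $\theta'$-graph $G'$ touches $N\geq1$ successors that carry $\theta$. We claim that
\begin{equation}\label{eq:cordoba}
N\lesssim\delta bM.
\end{equation}
Pick a point of $G'\cap5R'$ for each of these squares. Keep $N'\gtrsim N$ of the points with mutual distances at least $100/\sin(6\alpha)$, and list them as $p_1,\dots,p_{N'}$ in order along $G'$. Then $|p_i-p_j|\gtrsim|i-j|$, and $N'\lesssim M$ by (b). Let $I_i$ be the corresponding segment, which has an endpoint within distance $8$ of $p_i$. Let $U_i$ be the $1$-neighborhood of $I_i$.

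For $i\neq j$, the vector $p_j-p_i$ makes an angle at least $6\alpha$ with $I_i$. So $I_j$ has an endpoint at distance at least $|p_i-p_j|\sin(6\alpha)-16$ from the line through $I_i$. If $U_i$ meets $U_j$, then $I_j$ also comes within distance $2$ of that line, and hence
$$M\sin\angle(I_i,I_j)\geq|p_i-p_j|\sin(6\alpha)-18\gtrsim|i-j|.$$
Thus $U_i\cap U_j$ has area $\lesssim M/|i-j|$, and $\int(\sum_i\mathbf 1_{U_i})^2\lesssim N'Mb$. By the Cauchy--Schwarz inequality, $\bigcup_iU_i$ has area $\gtrsim N'M/b$. On the other hand, this union lies in $9R$ and within distance $3$ of $E$, so its area is $\lesssim\delta M^2$. This proves \eqref{eq:cordoba}. The same bound holds with $\theta$ and $\theta'$ exchanged.

Form $\cH(R)$ by adding to $\cH_0$ the successors that carry $\theta$, and form $\cH'(R)$ by adding to $\cH_0'$ those that carry $\theta'$. Then (ii) holds. Property (i) holds once $\delta b=2^{-q}qh$ is sufficiently small, which happens for some $q\lesssim\log(2h)$.
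\end{proof}

\subsection{The contest between two directions}
Lemma \ref{lem:block} allows a graph to lose a fraction $\kappa$ of its length in every block, which is not summable. A counter corrects this.

\begin{lemma}\label{lem:contest}
One can declare exactly one of $\theta,\theta'$ the winner at each $Q\in\cD_E$ in such a way that, for each $\theta$-graph $G$,
\begin{equation}\label{eq:contest}
\sum_{\substack{Q\in\cD_E\text{ touched by }G\\ s(Q)\leq8\ell(G),\ \theta\text{ loses at }Q}}s(Q)\lesssim b^2\ell(G),
\end{equation}
and the same holds with $\theta'$ in place of $\theta$.
\end{lemma}
\begin{proof}
Fix an integer $t_*$ with $M^{-t_*}\geq\diam(E)$. For $t\geq t_*$, let $\mathcal R_t$ consist of the squares of $\cD_E$ with side $M^{-t}$. Set $\lambda=0$ on $\mathcal R_{t_*}$. If $R'$ is a successor of $R\in\mathcal R_t$, set
$$\lambda(R')=\begin{cases}\min\{\lambda(R)+1,b\}&\text{if }R'\notin\cH'(R),\\ \max\{\lambda(R)-1,-b\}&\text{if }R'\notin\cH(R),\\ \lambda(R)&\text{if }R'\in\cH(R)\cap\cH'(R).\end{cases}$$
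If $s(Q)\leq M^{-t_*}$, let $R$ be the smallest square of $\bigcup_t\mathcal R_t$ containing $Q$. Then $\theta$ wins at $Q$ if $\lambda(R)>0$, and $\theta'$ wins otherwise. At larger squares the winner is arbitrary. There are at most four of those in each generation, so they contribute $\lesssim\ell(G)$ to \eqref{eq:contest}.

Fix a $\theta$-graph $G$. Let $t_0$ be the least $t\geq t_*$ with $3M^{-t}\leq\ell(G)$, and let $\mathcal R_t(G)$ consist of the squares of $\mathcal R_t$ touched by $G$. The squares in \eqref{eq:contest} with $M^{-t_0}<s(Q)\leq M^{-t_*}$ occupy $\lesssim b$ generations, so by (a) they contribute $\lesssim b\ell(G)$. Every smaller square in \eqref{eq:contest} takes its winner from some $R\in\mathcal R_t(G)$ with $t\geq t_0$. By (b), each such $R$ accounts for $\lesssim b\,s(R)$. It therefore suffices to prove that
\begin{equation}\label{eq:goal}
\sum_{t\geq t_0}Z_t\lesssim b\,\ell(G),\qquad\text{where}\quad Z_t=\sum_{\substack{R\in\mathcal R_t(G)\\\lambda(R)\leq0}}s(R).
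\end{equation}
The same argument, with $-\lambda$ in place of $\lambda$, will handle $\theta'$-graphs.

For $t\geq t_0$, call $R\in\mathcal R_t(G)$ \emph{regular} if $\beta_G(R)\leq1/M$ and all of $G\cap9R$ lies within $s(R)/M$ of $E$. Let $Y_t$ be the sum of $s(R)$ over the irregular squares of $\mathcal R_t(G)$.

\begin{claim}\label{claim:regular}
If $R$ is regular, then every successor of $R$ touched by $G$ lies in $\cH(R)$. Moreover, $\sum_{t\geq t_0}Y_t\lesssim M^2\ell(G)$.
\end{claim}
\begin{proof}
Let $R'$ be such a successor and $x\in G\cap5R'$. Since $\ell(G)\geq3s(R)$, there is $y\in G$ with $|x-y|=s(R)$. The subarc between $x$ and $y$ lies in $9R$. Let $L$ attain $\beta_G(R)$. Each point of $[x,y]$ has the same projection to $L$ as some point of this subarc, and is within $s(R)/M$ of that point. Hence $[x,y]$ lies within $2s(R')$ of $E$, and $R'$ carries $\theta$.

By \eqref{eq:tstQ}, the squares with $\beta_G(R)>1/M$ contribute $\lesssim M^2\ell(G)$ to $\sum Y_t$. For the other irregular squares we argue as in \cite[Lemma 4.3]{DES}. Each has a subarc of $G$ of length $s(R)/(2M)$, inside $10R$, on which
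$$s(R)/(2M)\leq\dist(\cdot,E)\leq10s(R).$$
A point of $G$ lies on such subarcs for boundedly many $t$, and for boundedly many $R$ for each $t$. These squares therefore contribute $\lesssim M\ell(G)$.
\end{proof}

Now define
$$\phi(R)=\Lambda^{-\lambda(R)}-\Lambda^{-b}\geq0,\qquad\Phi_t=\sum_{R\in\mathcal R_t(G)}\phi(R)s(R).$$
Every square of $\mathcal R_{t+1}(G)$ is a successor of some $R\in\mathcal R_t(G)$. Consider the touched successors $R'$ of one such $R$.
\begin{itemize}
\item Those outside $\cH'(R)$ have total side length at most $A\,s(R)$, and satisfy $\phi(R')\leq\phi(R)/\Lambda$.
\item Those in $\cH'(R)$ have total side length at most $\kappa s(R)$. If $\lambda(R)<b$, they satisfy $\phi(R')\leq\Lambda^{1-\lambda(R)}\leq2\Lambda\phi(R)$. If $\lambda(R)=b$, they satisfy $\phi(R')\leq\Lambda^{1-b}$, and in fact $\phi(R')=0$ when $R$ is regular, by Claim \ref{claim:regular}.
\end{itemize}
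Since $A/\Lambda+2\Lambda\kappa=\frac12$ and $\kappa\Lambda^{1-b}\leq4^{-b}=M^{-2}$, we obtain
$$\Phi_{t+1}\leq\tfrac12\Phi_t+M^{-2}Y_t\qquad(t\geq t_0).$$

By (a), $\Phi_{t_0}\lesssim\Lambda^b\ell(G)$. Put $t_1=t_0+\lceil b\log_2\Lambda\rceil$. Iterating the last inequality and using Claim \ref{claim:regular} gives
$$\sum_{t\geq t_1}\Phi_t\lesssim2^{t_0-t_1}\Phi_{t_0}+M^{-2}\sum_{t\geq t_0}Y_t\lesssim\ell(G).$$
For $t\geq t_1$ we use $Z_t\leq2\Phi_t$. For the $\lesssim b$ earlier values of $t$, we use $Z_t\lesssim\ell(G)$, which follows from (a). This proves \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:plane}}
Apply Lemma \ref{lem:contest} to each unordered transverse pair in $\Theta$. For $Q\in\cD_E$, let $\tau(Q)$ be spanned by an element of $\Theta$ that wins all of its contests at $Q$. If there is no such element, let $\tau(Q)$ be any line.

Let $\Gamma$ be a curve, and let $\mathcal Q\subseteq\cD_E$ be as in Lemma \ref{lem:graphs}. Fix $Q\in\mathcal Q$ and let $G_i$ be the graph provided for $Q$, say a $\theta$-graph. It touches $Q$, and $s(Q)\leq8\ell(G_i)$.

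Suppose that $\theta$ wins all of its contests at $Q$. Two transverse vectors cannot both do so, and hence $\tau(Q)$ makes an angle less than $10\alpha$ with $\theta$. The chord in Lemma \ref{lem:graphs}(ii) makes an angle at most $2\alpha$ with $\theta$, and an angle $O(\beta_\Gamma(Q))$ with a line attaining $\beta_\Gamma(Q)$. Therefore
$$\beta_\Gamma^{\tau(Q)}(Q)\leq C_1(\alpha+\beta_\Gamma(Q))$$
with $C_1$ absolute.

Choose $\alpha\leq\eta/(4C_1)$. Then $\beta^{\tau(Q)}_\Gamma(Q)>\eta/2$ is possible only if $\beta_\Gamma(Q)>\alpha$ or if $\theta$ loses a contest at $Q$. By \eqref{eq:tstQ} and Lemmas \ref{lem:graphs} and \ref{lem:contest}, the sides of these squares add up to $\lesssim h^2\log^2(2h)\,\ell(\Gamma)$, independently of $\mathcal Q$.

Finally, given $B=B(z,2^{1-j})\in\cF$, let $Q_B$ be the dyadic square of side $2^{1-j}$ containing $z$, and set $\tau(B)=\tau(Q_B)$. Then $B\subseteq3Q_B$ and $4B\subseteq9Q_B$, so $\beta^L_\Gamma(B)\leq2\beta^L_\Gamma(Q_B)$ for every $L$. The map $B\mapsto Q_B$ is bounded-to-one, and the proposition follows. \qed

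\section{The lower bound}\label{sec:lower}

In this section, we identify $\RR^2$ with a plane in the Hilbert space $\bX$. All implied constants are absolute.

\begin{proposition}\label{prop:lower}
Let $E\subseteq\bX$ have at least two points, and let $N\geq2$. Let $\mathcal U$ be a family containing at least half of the unit dyadic squares in $[0,N)^2$. Suppose that for each $U\in\mathcal U$ there is a point $e(U)\in E$ within distance $2$ of every point of $U$.

Then for each random order on $E$, there is $S\subseteq E$ with $2\leq|S|\leq N$ and
$$\EE[\cost_\prec(S)]\gtrsim\sqrt{\log N}\,\tsp(S).$$
\end{proposition}

The idea of collecting backtracks at many scales goes back to \cite{BG,HKL}; see also \cite{Kravaris}. We average over placements of one curve, much as \cite[Theorem 1.17]{DES} averages over lines. As in \cite[Section 8]{DES}, the curve turns by a small angle at every scale and yet has controlled length. The backtracks come from the fact that every circle has a first point.

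\subsection{Construction of the curve}
Let $m$ be the largest integer with $16\cdot5^{m^2}\leq N$. We may assume that $N$, and hence $m$, is large, since otherwise any two-point set will do. Set $k=m^2$ and $a=2\pi/m$.

Let $\Gamma_0$ be a horizontal segment of length $16$. Form $\Gamma_{j+1}$ by joining end to end five copies of $\Gamma_j$, rotated by the angles $0,-a,0,a,0$. The chord of $\Gamma_j$ has length $r_j=16(3+2\cos a)^j$. Since $ka^2=4\pi^2$, we have $r_j\approx5^j$ for $j\leq k$. By induction, $\Gamma_j$ lies within $ar_j$ of its chord.

The copies of $\Gamma_j$ that make up $\Gamma_k$ are its \emph{pieces} of level $j$. The third of the five subpieces of a piece is a \emph{middle piece}. If $P$ is a middle piece, we write $P_-$ and $P_+$ for its two neighbors. We \emph{mark} the midpoints of the $5^k$ edges of $\Gamma_k$.

\begin{claim}\label{claim:separate}
Let $P$ be a middle piece of level $j$. If $x\in P$ and $y\notin P_-\cup P\cup P_+$ are marked points, then $|x-y|\geq r_j/2$.
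\end{claim}
\begin{proof}
Let $z$ be an endpoint of a piece of level $i$, and let $P^0\subset\dots\subset P^i$ be the pieces within it that have $z$ as an endpoint. Their chords all lie on one ray from $z$. A point of $P^l\setminus P^{l-1}$ is within $ar_l$ of this ray, and its coordinate along the ray is at least $r_{l-1}/2$. Thus $P^i$ lies in the cone with vertex $z$ and half-angle $10a$ about the ray.

Consider the smallest piece containing $x$ and $y$. They lie in different subpieces, of some level $i\geq j$. If these subpieces are not consecutive, then projecting to the chord gives $|x-y|\geq r_i/2$.

If they are consecutive, then $i>j$. Let $z$ be their common endpoint. The two cones at $z$ are nearly opposite, so $|x-y|\geq|x-z|$. The piece of level $j$ at $z$ is not a middle piece, so it does not contain $x$. By the first paragraph, $|x-z|\geq r_j/2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}
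Write $e(x)=e(U)$ if $x\in U\in\mathcal U$, and leave $e$ undefined elsewhere. For an orientation-preserving rigid motion $g$ of $\RR^2$ and a copy $P$ of some $\Gamma_j$, let $S_g(P)$ be the set of points $e(gx)$, where $x$ is a marked point of $P$. Put $S_g=S_g(\Gamma_k)$. Following $g\Gamma_k$ shows that
\begin{equation}\label{eq:tspSg}
|S_g|\leq5^k\leq N,\qquad\tsp(S_g)\leq20\cdot5^k.
\end{equation}

Let $\nu$ be Haar measure on the group of these motions, normalized so that $\nu\{g:gx\in U\}$ is the area of $U$. This measure is invariant on both sides. The set $\Omega=\{g:S_g\neq\emptyset\}$ has $\nu(\Omega)\lesssim N^2$.

Fix an order on $E$. Call a middle piece $P$ a \emph{pit} for $g$ if $S_g(P)$ is non-empty and its first point is also the first point of $S_g(P_-)\cup S_g(P)\cup S_g(P_+)$.

\begin{claim}\label{claim:pit}
For each middle piece $P$, we have $\nu\{g:P\text{ is a pit for }g\}\geq N^2/(2m)$.
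\end{claim}
\begin{proof}
There is a rotation $\psi$ by the angle $a$ that takes $P_-$ to $P$ and $P$ to $P_+$, and $\psi^m$ is the identity. Suppose that $S_g(P)\neq\emptyset$, which holds on a set of measure at least $N^2/2$. Choose $i\in\{0,\dots,m-1\}$ so that $S_{g\psi^i}(P)$ contains the first point of the union of these $m$ sets. Then $P$ is a pit for $g\psi^i$. The claim follows from the invariance of $\nu$.
\end{proof}

Let $P$ be a pit of level $j$ for $g$, with first point $p$. If $p$ has a predecessor in $S_g$, then this predecessor comes from a marked point outside $P_-\cup P\cup P_+$. By Claim \ref{claim:separate}, it is at distance at least $r_j/2-4\geq r_j/4$ from $p$.

The same claim shows that $p$ is the first point of at most one pit of each level. Since the $r_j$ grow geometrically, the sum of $r_j$ over the pits with first point $p$ is bounded by a multiple of the length of the step into $p$. If $p=\min S_g$, it is bounded by a multiple of $r_k$. Hence, for $g\in\Omega$,
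$$\cost_\prec(S_g)+r_k\gtrsim\sum_{j<k}r_j\cdot\#\{\text{pits of level }j\text{ for }g\}.$$

There are $5^{k-j-1}$ middle pieces of level $j$. By Claim \ref{claim:pit},
$$\int_\Omega\big(\cost_\prec(S_g)+r_k\big)\,d\nu(g)\gtrsim\frac km\,5^kN^2=m\,5^kN^2.$$
The sets $S_g$ do not depend on the order, so we may take expectations. As $\nu(\Omega)\lesssim N^2$ and $m$ is large, some $g$ has $\EE[\cost_\prec(S_g)]\gtrsim m5^k$. Since $m\approx\sqrt{\log N}$, the proposition follows from \eqref{eq:tspSg}. \qed

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:hilbert} and \ref{thm:plane}}\label{sec:proofs}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:hilbert}]
Suppose that $E$ badly fits $2$-planes. Its finite subsets do so with the same constant, and they are uniformly doubling. By Theorem \ref{thm:DES}, they have $(\eta_0,K)$-tangent fields with a common $K$. Proposition \ref{prop:tour} and Lemma \ref{lem:compact} then give the required order in $\RR^d$, and the required random order in Hilbert space.

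Suppose instead that $E$ does not badly fit $2$-planes, and let $N\geq2$. After rescaling, there is a flat square of side $N$ that lies within distance $1$ of $E$. Proposition \ref{prop:lower} applies, with $\mathcal U$ the family of all its unit squares. This gives the lower bound in Theorem \ref{thm:main}. As $N$ is arbitrary, it also shows that every random order has infinite ratio.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
Every finite subset of $E$ has halving depth at most $h(E)$. The upper bound therefore follows from Propositions \ref{prop:plane} and \ref{prop:tour} and Lemma \ref{lem:compact}.

The lower bound is trivial if $h(E)=1$. Otherwise let $1\leq i<h(E)$. There is a dyadic square in which more than half of the $4^i$ subsquares of depth $i$ meet $E$. After rescaling, Proposition \ref{prop:lower} applies with $N=2^i$, so every random order has ratio $\gtrsim\sqrt i$. Take $i=h(E)-1$, or let $i\to\infty$ if $h(E)=\infty$.
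\end{proof}

\end{document}
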